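# Optimal Liouville theorems and blow-up rates for $\partial_t^\alpha u+(-\Delta)^s u=u^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $n\ge1$ and $0<\alpha,s\le 1$, we prove that $\partial_t^\alpha u+(-\Delta)^su=u^p$ has no nontrivial nonnegative entire solution in the whole Sobolev subcritical range. No boundedness, decay or symmetry is assumed. We deduce that finite-time blow-up of nonnegative solutions is always of type I in this range. For the fractional heat equation ($\alpha=1$) we also prove universal estimates in arbitrary domains, and we show that bounded nonnegative self-similar blow-up profiles are constant, up to and including the critical exponent.

## 1. Introduction

Let $n\ge1$, $0<\alpha\le1$, $0<s\le1$ and $p>1$. We study
$$\mathcal Lu:=\partial_t^\alpha u+(-\Delta)^su=u^p,\qquad u\ge0. \tag{1}$$
Here $\partial_t^1=\partial_t$, and for $\alpha<1$
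$$\partial_t^\alpha u(t)=\frac{\alpha}{\Gamma(1-\alpha)}\int_0^\infty\frac{u(t)-u(t-h)}{h^{1+\alpha}}\,dh$$
is the Marchaud derivative. Put
$$\beta=\frac1{p-1},\qquad \kappa=\beta^\beta,\qquad p_S=\frac{n+2s}{n-2s}\quad(p_S=\infty\text{ if }n\le2s).$$

A measurable $u\ge0$ on $\mathbb R^{n+1}$ is a *weak solution* in an open set $U$ if $u\in L^p_{\rm loc}(U)$ and
$$u\,\mathcal L^*\varphi\in L^1(\mathbb R^{n+1}),\qquad \int u\,\mathcal L^*\varphi=\int u^p\varphi\qquad\text{for all }\varphi\in C_c^\infty(U).$$
A *solution* is a weak solution that is continuous in $U$. It is *entire* if $U=\mathbb R^{n+1}$. Classical pointwise solutions are solutions: the equation and the sign of $u$ make the nonlocal tails locally bounded, so Fubini's theorem applies.

### Previous results

Guo, Ma and Zhang [GMZ] proved that bounded entire solutions of the linear equation $\mathcal Lu=0$ are constant. A priori estimates for superlinear problems require a Liouville theorem for (1) instead. The following was known.

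- **Steady states.** There are no positive ones for $p<p_S$ [GS, Li, CLO]. For $p=p_S$, a multiple of $(1+|x|^2)^{-(n-2s)/2}$ is one.
- **The case $\alpha=s=1$.** Giga and Kohn [GK] classified the bounded self-similar profiles for $p\le p_S$. Quittner [Q] proved the Liouville theorem for all $p<p_S$, using their monotonicity formula. Universal estimates follow by [PQS].
- **The case $\alpha=1$, $s<1$.** Nonexistence for $p\le1+2s/n$ follows from Sugitani [Su]. Deng, Sire, Wei and Wu [DSWW] found a monotonicity formula for $s=\frac12$, $n\le4$ and $p<p_*(n)$, where $p_*(n)<p_S$. In that range they classified the profiles, including sign-changing ones, and proved type I blow-up of nonnegative solutions whose gradient decays.
- **The case $\alpha<1$.** I know of no nonexistence result for entire solutions beyond Fujita-type ranges.
- **The operator $(\partial_t-\Delta)^s$.** For this different operator, which has a local parabolic extension, Sire, Wei, Wu and Ye [SWWY] classified the profiles. Guo, Ouyang and Xie [GOX] recently proved the optimal Liouville theorem for $n\ge2$.

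### New results

**Theorem 1.** *Let $n\ge1$, $0<\alpha\le1$, $0<s\le1$ and $1<p<p_S$. Every entire solution of (1) is identically zero.*

The statement fails at $p=p_S$. To my knowledge, the full range is new for every $(\alpha,s)\ne(1,1)$.

**Theorem 2.** *Let $1<p<p_S$. There is $C=C(n,\alpha,s,p)$ with the following properties.*

*(i) Let $\alpha=1$, $s<1$, let $\Omega\subset\mathbb R^n$ be open, and let $-\infty\le T_1<T_2\le\infty$. Every solution in $\Omega\times(T_1,T_2)$, with arbitrary nonnegative exterior values, satisfies*
$$u(x,t)\le C\big[(t-T_1)^{-\beta}+(T_2-t)^{-\beta}+\operatorname{dist}(x,\partial\Omega)^{-2s\beta}\big].$$

*(ii) Let $0<\alpha,s\le1$ and $T<\infty$. If $u$ is a solution in $\mathbb R^n\times(0,T)$ that is bounded on $\mathbb R^n\times(-\infty,T']$ for each $T'<T$, then*
$$\limsup_{t\uparrow T}\,(T-t)^{\alpha\beta}\|u(\cdot,t)\|_\infty\le C.$$

By (i), all global solutions of the fractional heat equation in $\mathbb R^n$ obey $u\le Ct^{-\beta}$. Part (ii) includes the Caputo problem with bounded data $u_0$: set $u=u_0$ for $t\le0$. Its rate is attained by the solution $c(T-t)^{-\alpha\beta}$.

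**Theorem 3.** *Let $n\ge1$, $0<s<1$ and $1<p\le p_S$, $p<\infty$. The only bounded nonnegative $C^2$ solutions of*
$$(-\Delta)^sw+\frac1{2s}\,y\cdot\nabla w+\beta w=w^p\quad\text{in }\mathbb R^n \tag{2}$$
*are $w\equiv0$ and $w\equiv\kappa$.*

We do not classify general ancient solutions, and we do not treat sign-changing solutions.

### Method

For Theorem 1 we show that a dissipation $\mathcal D$ controls a local integral of $u^r$ *sublinearly*, while that integral controls $\mathcal D$ linearly. Hence $\mathcal D$ is universally bounded, and scaling forces it to vanish.

Using the elliptic theorem to bound $u$ where the dissipation is small is an idea from [Q]. Combining a level-set estimate with a local energy inequality is also the strategy of [GOX]. The operator $\mathcal L$ raises two further difficulties.

1. The far-field term of $(-\Delta)^s$ has no smoothing in $t$, and the memory term has none in $x$. Pointwise blow-up arguments therefore lose compactness. We normalize by a fractional maximal function instead (Section 3).
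2. For $\alpha<1$ the energy flux contains $u_t$, which the dissipation does not control. We estimate the flux in mixed Sobolev spaces (Section 5).

Theorem 3 is independent of Theorem 1. We move planes in the variable $\log|y|$, as Busca and Manásevich [BM] did for local elliptic systems. In this variable the fractional Laplacian has a nonsymmetric kernel, which we handle by decomposing it into intervals.

## 2. Preliminaries

Constants may depend on $n,\alpha,s,p$ and on fixed auxiliary exponents, but never on the solution unless stated.

Write $z=(x,t)$ and
$$\delta_\lambda z=(\lambda^{1/2s}x,\lambda^{1/\alpha}t),\qquad d=\frac n{2s}+\frac1\alpha,\qquad Q_\lambda(z)=z+\delta_\lambda\big((-1,1)^{n+1}\big).$$
Put $Q_\lambda=Q_\lambda(0)$. Then $|Q_\lambda|=c\lambda^d$ and $Q_1+Q_1\subset Q_4$. The mean of $f$ over $Q$ is $\operatorname{av}_Qf$. Equation (1) is invariant under
$$u\mapsto u_{z,\lambda}=\lambda^\beta u(z+\delta_\lambda\,\cdot).$$
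We often use $p\beta=\beta+1$.

The first lemma is the doubling argument of [PQS].

**Lemma 4.** *Let $k>0$, and let $M\ge0$ be a function with $M(0)>0$ that is bounded on $Q_{9k/M(0)}$. There is $z\in Q_{4k/M(0)}$ such that $M(z)\ge M(0)$ and $M\le4M(z)$ on $Q_{k/M(z)}(z)$.*

*Proof.* The set $Q_\lambda(z)$ is the ball of radius $\sqrt\lambda$ for the metric $\max(|x-x'|_\infty^s,|t-t'|^{\alpha/2})$. Start at $0$. While the last assertion fails at the current point, move to a point that violates it. Step $j\ge0$ has length less than $2^{-j}\sqrt{k/M(0)}$, so we stay in $Q_{4k/M(0)}$. The process stops because $M$ is bounded. ∎

### Averages

Take $\psi\in C_c^\infty(Q_2)$ with $0\le\psi\le1$ and $\psi=1$ on $Q_1$, and an integer $l\ge\beta+1$. By convexity, $\mathcal L^*\psi^l\le l\psi^{l-1}\mathcal L^*\psi$. So $\phi_\lambda=\psi^l\circ\delta_\lambda^{-1}$ satisfies
$$\mathcal L^*\phi_\lambda\le C\lambda^{-1}\phi_\lambda^{1/p}. \tag{3}$$
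Test (1) with translates of $\phi_\lambda$ and apply Hölder's inequality. Every entire weak solution then satisfies
$$\operatorname{av}_{Q_\lambda(z)}u^p\le C\lambda^{-\beta-1},\qquad \operatorname{av}_{Q_\lambda(z)}u\le C\lambda^{-\beta}\qquad\text{for all }z,\lambda. \tag{4}$$

### Kernels

The symbol of $\mathcal L$ is $\ell(\xi,\tau)=(i\tau)^\alpha+|\xi|^{2s}$. Let $P_\lambda$ be the probability measure with Fourier transform $e^{-\lambda\ell}$. It is the product of the heat kernel $G_\lambda(x)$ of $(-\Delta)^s$ and a one-sided stable law in $t$. For $\alpha=1$ that law is the Dirac mass at $t=\lambda$.

Fix $0\le\zeta\in C_c^\infty(\frac12,1)$ with integral one, and set
$$K_\lambda=\int\zeta(b)P_{\lambda b}\,db,\qquad \widetilde K_\lambda=\int b\,\zeta(b)P_{\lambda b}\,db.$$
These are functions. They satisfy $0\le\widetilde K_\lambda\le K_\lambda$, $\int K_\lambda=1$ and $K_\lambda=\lambda^{-d}K_1\circ\delta_\lambda^{-1}$. The classical bounds for stable densities and their derivatives [BG, Z] give
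$$K_1+|\nabla K_1|\le C\Phi,\qquad \Phi(x,t)=(1+|x|)^{-n-2s}(1+|t|)^{-1-\alpha}. \tag{5}$$
For $\alpha=1$, simply note that $K_1=\zeta(t)G_t(x)$. We also have $|\mathcal L^*\varphi|\le C_\varphi\Phi$ for every test function $\varphi$.

Summing over the cubes $Q_\mu(y)$, $y\in\delta_\mu\mathbb Z^{n+1}$, we obtain from (5), for $f\ge0$:

- **(K1)** $K_\mu*f\le C\sup_y\operatorname{av}_{Q_\mu(y)}f$.
- **(K2)** If $\mu\le1$, then $(K_\mu1_{Q_1})*f(z)\le C\sup_{y\in Q_1(z)}\operatorname{av}_{Q_\mu(y)}f$.
- **(K3)** If $\mu\le1$, then $\int_{Q_1^c}K_\mu\le C\mu$ and $(K_\mu1_{Q_1^c})*f\le C\mu\sup_y\operatorname{av}_{Q_\mu(y)}f$.

If $f$ and $\mathcal Lf$ have uniformly bounded $L^1$ norms on unit cubes, then
$$f=K_\lambda*f+\int_0^\lambda\widetilde K_\mu*\mathcal Lf\,d\mu. \tag{6}$$
Indeed, $\frac d{d\mu}K_\mu*f=-\widetilde K_\mu*\mathcal Lf$ for $f\in C_b^\infty$, and the general case follows by mollification. By (4), formula (6) applies to every entire weak solution.

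**Lemma 5.** *If $p<p_S$, every bounded entire solution that is independent of $t$ vanishes.*

*Proof.* Let $\lambda\to\infty$ in (6). By (4) and (K1), $u=\int_0^\infty G_\mu*u^p\,d\mu$. If $n\le2s$, then $\int_0^\infty G_\mu\,d\mu\equiv\infty$, so $u=0$. If $n>2s$, then $u=c|x|^{2s-n}*u^p$. By [Li, Theorem 1.4], for every $n\ge1$ with $n>2s$ and every $1<p<p_S$, this integral equation has no positive locally bounded solution. ∎

## 3. Compactness

The next proof uses the splitting familiar from Adams' theorem on Riesz potentials in Morrey spaces [A].

**Lemma 6.** *Let $u$ be an entire weak solution and $0<a<\beta+1$. Suppose that*
$$\operatorname{av}_{Q_\lambda(z)}u^p\le A\lambda^{-a}\qquad(0<\lambda\le1) \tag{7}$$
*for all $z\in\mathbb R^{n+1}$.*

*(i) If $a>1$ and $1\le r<a/(a-1)$, then for every $z_0$*
$$\big(\operatorname{av}_{Q_\lambda(z_0)}u^r\big)^{1/r}\le C_A\lambda^{1-a}\qquad(0<\lambda\le1).$$
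*If also $a\ge\beta$, it suffices here that (7) hold for $z\in Q_4(z_0)$.*

*(ii) The function $u$ is bounded and globally Lipschitz.*

*Proof.* Put $F_\mu=\widetilde K_\mu*u^p$. For $0<\mu,\lambda\le1$ we claim that
$$F_\mu\le C\mu^{-a}\ \text{ on }Q_1(z_0),\qquad \operatorname{av}_{Q_\lambda(z_0)}F_\mu\le C\lambda^{-a}\ \text{ if }\mu\le\lambda. \tag{8}$$
Under the global hypothesis, this follows from (K1) and Fubini's theorem.

Under the local hypothesis, split the kernel at $Q_1$. The inner part is handled by (K2) and Fubini's theorem. By (K3) and (4), the outer part contributes at most $C\mu^{-\beta}$ to the first quantity and $C\mu\lambda^{-\beta-1}\le C\lambda^{-\beta}$ to the second. Since $a\ge\beta$, (8) follows.

(i) Use (6) at scale $1$, the bound $K_1*u\le C$, and interpolation between the two bounds in (8):
$$\big(\operatorname{av}_{Q_\lambda(z_0)}u^r\big)^{1/r}\le C+C\lambda^{-a/r}\int_0^\lambda\mu^{-a(1-1/r)}d\mu+C\int_\lambda^1\mu^{-a}d\mu\le C\lambda^{1-a}.$$

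(ii) If $1<a<\beta+1$, then $p<a/(a-1)$. So (i) gives (7) with $a'=p(a-1)$ in place of $a$, and
$$\beta+1-a'=p(\beta+1-a).$$
After finitely many steps (7) holds with some $a<1$. (If the value $1$ occurs, increase it slightly and take one more step.) Now (6) and (8) show that $u$ is bounded.

By (6), the quantity $N(y)=\|u(\cdot+y)-u\|_\infty$ satisfies
$$N(y)\le C_\lambda\|u\|_\infty|y|+\lambda p\|u\|_\infty^{p-1}N(y).$$
For small $\lambda$ the last term is absorbed. ∎

In particular, every bounded entire solution is Lipschitz.

Now fix $a$ with $\max(1,\beta)<a<\beta+1$, and define
$$M_u(z)=\Big(\sup_{\lambda>0}\lambda^a\operatorname{av}_{Q_\lambda(z)}u^p\Big)^{1/(\beta+1-a)}.$$
For an entire solution, $M_u$ is locally bounded, by continuity and (4). It is positive everywhere unless $u\equiv0$. It scales by $M_{u_{z,\lambda}}(y)=\lambda M_u(z+\delta_\lambda y)$.

**Proposition 7.** *Let $u_k$ be entire solutions with $M_{u_k}(0)\ge c>0$. There are $z_k\in Q_{4k/c}$ and $0<\lambda_k\le1/c$ such that a subsequence of $v_k=(u_k)_{z_k,\lambda_k}$ converges in $L^p_{\rm loc}$ and almost everywhere to a bounded nonzero entire solution.*

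*Proof.* Apply Lemma 4 to $M_{u_k}$ and set $\lambda_k=1/M_{u_k}(z_k)$. Then
$$M_{v_k}(0)=1,\qquad M_{v_k}\le4\ \text{ on }Q_k.$$
By the local form of Lemma 6(i), $(v_k)$ is bounded in $L^r_{\rm loc}$ for some $r>p$.

By (4) and (6), $\|v_k-K_\lambda*v_k\|_{L^1(Q_1(z))}\le C\lambda$ for all $z$. For fixed $\lambda$, the functions $K_\lambda*v_k$ are uniformly bounded and uniformly Lipschitz, by (4) and (5). So $(v_k)$ is precompact in $L^1_{\rm loc}$, and hence in $L^p_{\rm loc}$.

Let $v$ be a subsequential limit. The bounds (4) and $|\mathcal L^*\varphi|\le C_\varphi\Phi$ let us pass to the limit in the weak formulation. Moreover, $v$ satisfies (7) at every point. By Lemma 6(ii), $v$ is a bounded entire solution.

It remains to show that $v\ne0$. By Lemma 6(i) and (4),
$$\lambda^a\operatorname{av}_{Q_\lambda}v_k^p\le\begin{cases}C\lambda^{a-p(a-1)},&\lambda\le1,\\ C\lambda^{a-\beta-1},&\lambda\ge1.\end{cases}$$
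The first exponent is positive and the second is negative. The supremum of the left side over $\lambda$ equals $1$, so it is attained in a compact subset of $(0,\infty)$ independent of $k$. Convergence in $L^p_{\rm loc}$ gives $v\ne0$. ∎

## 4. Dissipation controls size

In Sections 4–6 we assume $p<p_S$, which is equivalent to $2\beta+1>n/(2s)$. We can therefore fix
$$\sigma\in\Big(1+\frac\alpha2,\,1+\alpha\Big)\quad\text{such that}\quad\vartheta:=2\beta-\frac n{2s}+\frac{\sigma-1}\alpha>0.$$
From now on
$$r=2+\frac{1+\alpha/2}{\alpha\beta},\qquad q=2+\frac\sigma{\alpha\beta}.$$
Then $p+1<r<q$ and $\vartheta+d=\beta q$.

For a box $B\times I$, define
$$D(u;B\times I)=\int_B\int_I\int_I\frac{|u(x,t)-u(x,t')|^2}{|t-t'|^{1+\sigma}}\,dt\,dt'\,dx.$$
A change of variables gives
$$D(u_{z,\lambda};Q_R)=\lambda^\vartheta D(u;Q_{R\lambda}(z)). \tag{9}$$
Set
$$\mathcal D(u)=\sup_zD(u;Q_4(z)),\qquad \mathcal I(u)=\sup_z\int_{Q_1(z)}u^r.$$
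Both are finite for bounded entire solutions, because these are Lipschitz and $\sigma<2$.

**Lemma 8.** *For each $\eta>0$ there is $R\ge1$ such that every entire solution with $K_1*u(0)\ge\eta$ satisfies $D(u;Q_R)\ge1/R$.*

*Proof.* Otherwise there are $u_k$ with $K_1*u_k(0)\ge\eta$ and $D(u_k;Q_{k^2})<k^{-2}$. By (4) and (5), a fixed cube contributes at least $\eta/2$ to $K_1*u_k(0)$. Hence $M_{u_k}(0)\ge c>0$.

Let $v_k\to v$ be given by Proposition 7. For fixed $R$ and large $k$ we have $Q_{R\lambda_k}(z_k)\subset Q_{k^2}$. Since $\vartheta>0$, (9) gives $D(v_k;Q_R)\le c^{-\vartheta}k^{-2}$. By Fatou's lemma, $v$ is independent of $t$. This contradicts Lemma 5. ∎

**Proposition 9.** *Every bounded entire solution satisfies $\mathcal I(u)\le C(1+\mathcal D(u))^{r/q}$.*

*Proof.* Let
$$S=\sup_{z,\ h>0}h^q\,|\{u>h\}\cap Q_1(z)|.$$
This is finite because $u$ is bounded. The layer-cake formula gives $\mathcal I(u)\le CS^{r/q}$ and
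$$\int_{Q_1(z)}u^p1_{\{u>b\}}\le\frac q{q-p}\,S\,b^{p-q}\qquad(b>0). \tag{10}$$
So it suffices to prove $S\le C(1+\mathcal D(u))$.

Choose $A$ with $\frac q{q-p}A^{-q}=\frac12$. Put $\eta=\frac12(4A^p)^{-\beta}$ and take $R$ from Lemma 8. To a level $h$ associate the scale $\lambda=\frac14A^{-p}h^{1-p}$. Then
$$\frac h2=\eta\lambda^{-\beta},\qquad\int_0^\lambda\widetilde K_\mu*(u^p1_{\{u\le Ah\}})\,d\mu\le\frac h4.$$
If $R\lambda>1$, then $h\le C$, and this level contributes at most $C$ to $S$.

Suppose $R\lambda\le1$. By (6), the set $\{u>h\}\cap Q_1(z_0)$ is covered by
$$E_1=\{K_\lambda*u\ge\eta\lambda^{-\beta}\}\cap Q_1(z_0)$$
and
$$E_2=\Big\{\int_0^\lambda\widetilde K_\mu*(u^p1_{\{u>Ah\}})\,d\mu\ge\frac h4\Big\}\cap Q_1(z_0).$$

For $z\in E_1$, Lemma 8 applied to $u_{z,\lambda}$ and (9) give $1\le R\lambda^\vartheta D(u;Q_{R\lambda}(z))$. Integrate over $z\in E_1$ and use Fubini's theorem:
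$$|E_1|\le R\lambda^\vartheta|Q_{R\lambda}|\,D(u;Q_4(z_0))\le C\lambda^{\beta q}\mathcal D(u)\le Ch^{-q}\mathcal D(u).$$
By Chebyshev's inequality, Fubini's theorem and (10),
$$|E_2|\le\frac{4\lambda}h\cdot\frac q{q-p}\,S\,(Ah)^{p-q}=\frac12Sh^{-q}.$$
Hence $S\le C+C\mathcal D(u)+S/2$. ∎

## 5. Size controls dissipation

**Proposition 10.** *Every bounded entire solution satisfies $\mathcal D(u)\le C(1+\mathcal I(u))$.*

*Proof.* Fix $\chi\in C_c^\infty(\mathbb R^{n+1})$ with $0\le\chi\le1$ and $\chi=1$ on $Q_4$. Write $f^z=f(\cdot+z)$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. For $a,b\in[0,1]$ set
$$\|f\|_{a,b}^2=\int\langle\tau\rangle^{2a}\langle\xi\rangle^{2b}|\hat f|^2\,d\xi\,d\tau,\qquad[f]_{a,b}=\sup_z\|\chi f^z\|_{a,b},$$
with the Fourier transform normalized to be unitary. Multiplication by a $C_b^\infty$ function is bounded for these norms. A partition of unity gives $\|\varphi f\|_{a,b}\le C_\varphi[f]_{a,b}$ for every $\varphi\in C_c^\infty$.

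*Step 1: the commutator.* For bounded $f$, let $\mathcal Cf=\mathcal L(\chi f)-\chi\mathcal Lf$. We claim that
$$\|\mathcal Cf\|_{a,0}\le C[f]_{a,s}. \tag{11}$$
Choose $\tilde\chi\in C_c^\infty$ equal to $1$ within distance $1$ of $\operatorname{supp}\chi$. For $\Xi=(\xi,\tau)$ and $\Xi'=(\xi',\tau')$ we have
$$|\ell(\Xi)-\ell(\Xi')|\le C|\tau-\tau'|^\alpha+|\xi-\xi'|^s(|\xi|^s+|\xi'|^s)\le C\langle\Xi-\Xi'\rangle^2\langle\xi'\rangle^s.$$
The Fourier transform of $\mathcal C(\tilde\chi f)$ is a constant multiple of
$$\int\hat\chi(\Xi-\Xi')\big(\ell(\Xi)-\ell(\Xi')\big)\widehat{\tilde\chi f}(\Xi')\,d\Xi'.$$
Since $\langle\tau\rangle^a\le C\langle\tau-\tau'\rangle\langle\tau'\rangle^a$ and $\hat\chi$ decays rapidly, Young's inequality gives $\|\mathcal C(\tilde\chi f)\|_{a,0}\le C\|\tilde\chi f\|_{a,s}$.

For the remaining part,
$$\mathcal C((1-\tilde\chi)f)=\chi\cdot\Pi*((1-\tilde\chi)f),$$
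where $\Pi$ is the jump measure of $\mathcal L$ restricted to $\{|z|\ge1\}$. This measure is finite, so Minkowski's inequality bounds the norm of this term by $C[f]_{a,0}$. This proves (11).

*Step 2: a Caccioppoli inequality.* Let $B_a(f,g)=\operatorname{Re}\int(1+|\tau|^{2a})\hat f\,\overline{\hat g}$. Suppose $f$ is bounded and $[f]_{a,s}+[\mathcal Lf]_{a,0}<\infty$. Since $\operatorname{Re}\ell\ge|\xi|^{2s}$, (11) gives
$$\begin{aligned}\|\chi f\|_{a,s}^2&\le CB_a(\mathcal L(\chi f),\chi f)+C\|\chi f\|_{a,0}^2\\&\le CB_a(\chi\mathcal Lf,\chi f)+C[f]_{a,s}[f]_{a,0}.\end{aligned}$$
Take the supremum over translates and absorb:
$$[f]_{a,s}^2\le C\sup_zB_a(\chi\mathcal Lf^z,\chi f^z)+C[f]_{a,0}^2. \tag{12}$$

The functions $u$, $u_t$, $\mathcal Lu$ and $\mathcal Lu_t=(u^p)_t$ are bounded. Applying (12) with $a=0$ to mollifications of $u$ and $u_t$ shows that $[u]_{1,s}<\infty$. This justifies all pairings and absorptions below.

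*Step 3: the nonlinear term.* Put $\nu=\frac12-\frac\alpha4$. Then
$$2\nu+\alpha=2(1-\nu),\qquad \nu<1-\nu<\frac{1+\alpha}2,\qquad r=p+1+\frac{2\nu}{\alpha\beta}.$$
We claim that
$$[u]_{\nu,s}^2\le C\big(1+\mathcal I(u)+[u]_{1-\nu,0}^2\big). \tag{13}$$
By (12), it suffices to estimate $B_\nu(\chi u^p,\chi u)$; translates are treated identically. Write $h=|t-t'|$ and $\Delta f=f(x,t)-f(x,t')$. Then
$$B_\nu(\chi u^p,\chi u)=\int\chi^2u^{p+1}+c\iiint\frac{\Delta(\chi u^p)\,\Delta(\chi u)}{h^{1+2\nu}}\,dt\,dt'\,dx.$$
The region $h>1$ contributes at most $C\int\chi^2u^{p+1}$, because the cross terms in the numerator are nonpositive.

For $h\le1$ the integrand is supported in a fixed compact set. With $U=\max(u(x,t),u(x,t'))$ we have
$$|\Delta(\chi u^p)\,\Delta(\chi u)|\le CU^{p-1}|\Delta u|^2+Ch^2U^{p+1}.$$
The last term contributes at most $C(1+\mathcal I(u))$. We split the other term according to the size of $U$.

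- Where $U^{p-1}\le h^{-\alpha}$, its integrand is at most $C|\Delta u|^2h^{-1-2(1-\nu)}$. This contributes at most $C[u]_{1-\nu,0}^2$.
- Where $U^{p-1}>h^{-\alpha}$, use $|\Delta u|\le U$. By symmetry we may assume $U=u(x,t)$. Integration in $t'$ gives at most
$$Cu^{p+1}\int_{u^{-1/(\alpha\beta)}}^\infty h^{-1-2\nu}\,dh=Cu^r.$$
This contributes at most $C\mathcal I(u)$.

This proves (13).

*Step 4: the energy identity.* Let $w=\chi u$, so that $\mathcal Lw=\chi u^p+\mathcal Cu$ in $L^2$. Pair this with $w_t$. Since
$$\operatorname{Re}\big(\ell(\xi,\tau)\,\overline{i\tau}\big)=\sin\frac{\pi\alpha}2\,|\tau|^{1+\alpha},$$
we obtain
$$\sin\frac{\pi\alpha}2\int|\tau|^{1+\alpha}|\hat w|^2=\frac{p-1}{p+1}\int\chi\chi_t\,u^{p+1}+\int w_t\,\mathcal Cu.$$
By (11), the last integral is at most
$$\|w\|_{1-\nu,0}\|\mathcal Cu\|_{\nu,0}\le C[u]_{1-\nu,0}[u]_{\nu,s}.$$
Use (13) and take the supremum over translates:
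$$[u]_{(1+\alpha)/2,\,0}^2\le C\big(1+\mathcal I(u)+[u]_{1-\nu,0}^2\big).$$
Since $1-\nu<(1+\alpha)/2$, interpolation gives
$$[u]_{1-\nu,0}^2\le\varepsilon[u]_{(1+\alpha)/2,\,0}^2+C_\varepsilon(1+\mathcal I(u)).$$
So that term can be absorbed. Finally, $\sigma<1+\alpha$ implies $\mathcal D(u)\le C[u]_{(1+\alpha)/2,\,0}^2$. ∎

### Proof of Theorem 1

Suppose there is a nonzero entire solution. Proposition 7, applied to a constant sequence, gives a bounded nonzero entire solution $u$.

By Propositions 9 and 10, every bounded entire solution $v$ satisfies
$$\mathcal D(v)\le C(1+\mathcal D(v))^{r/q}.$$
Since $r<q$ and $\mathcal D(v)<\infty$, it follows that $\mathcal D(v)\le C_0$, with $C_0$ independent of $v$.

Take $v=u_{0,\lambda}$. By (9), $D(u;Q_\lambda)\le C_0\lambda^{-\vartheta}$. Letting $\lambda\to\infty$ shows that $u$ is independent of $t$. This contradicts Lemma 5. ∎

## 6. Proof of Theorem 2

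**(i)** It suffices to show that every solution in $Q_R$ satisfies $u(0)\le CR^{-\beta}$. If this fails, scaling gives solutions $u_k$ in $Q_{10k}$ with $u_k(0)=1$. Apply Lemma 4 to $u_k^{p-1}$ and rescale. We obtain solutions $v_k$ in $Q_k$ with
$$v_k(0)=1,\qquad v_k\le4^\beta\ \text{ on }Q_k.$$

The bounded functions $f_k=v_k1_{Q_k}$ satisfy $\mathcal Lf_k=f_k^p+h_k$ weakly in $Q_{k/2}$, where
$$h_k(x,t)=c_{n,s}\int_{|y|_\infty\ge k^{1/2s}}\frac{v_k(y,t)}{|x-y|^{n+2s}}\,dy\ge0.$$
On $Q_{k/2}$, $h_k(x,t)$ is comparable to $h_k(0,t)$, uniformly in $k$. Test the equation with $\phi=\phi_{k/4}$. By (3) and Young's inequality,
$$\int(f_k^p+h_k)\phi\le\frac Ck\int f_k\phi^{1/p}\le\int f_k^p\phi+Ck^{d-\beta-1}.$$
Since $d=n/(2s)+1$, this gives
$$\int_{|t|<k/4}h_k(0,t)\,dt\le Ck^{-\beta}.$$
Hence the Duhamel integral
$$g_k(t)=\int_{-\infty}^tG_{t-\tau}*(h_k1_{Q_{k/4}})(\tau)\,d\tau$$
satisfies $0\le g_k\le Ck^{-\beta}$.

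The functions $f_k-g_k$ are uniformly bounded on $\mathbb R^{n+1}$, and $\mathcal L(f_k-g_k)=f_k^p$ in $Q_{k/4}$. A globally bounded solution of the fractional heat equation with bounded right side has interior Hölder norms controlled by these two bounds [FR, Theorem 1.3]. So a subsequence of $f_k$ converges locally uniformly. By dominated convergence the limit is an entire solution. It equals $1$ at the origin, contradicting Theorem 1.

**(ii)** Put $M(t)=\sup_{\mathbb R^n\times(-\infty,t]}u^{p-1}$. If the assertion fails, then for each $k$ there is a solution, with its own $T$, such that $(T-t_0)^\alpha M(t_0)>2k$ for times $t_0$ arbitrarily close to $T$.

Starting from such a $t_0$, replace $t$ by $t+(k/M(t))^{1/\alpha}$ whenever this multiplies $M$ by more than $4$. The increments sum to at most $\frac43(k/M(t_0))^{1/\alpha}<T-t_0$. So the process stops at some $t_*$ with
$$M\big(t_*+(k/M(t_*))^{1/\alpha}\big)\le4M(t_*).$$

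Set $\lambda=1/M(t_*)$. Choose $z_k=(x_k,t_k)$ with $t_k\le t_*$ and $u(z_k)^{p-1}\ge M(t_*)/2$. Since $M(t)\to\infty$ as $t\uparrow T$, taking $t_0$ close to $T$ ensures $t_k>T/2>(k\lambda)^{1/\alpha}$. Then $v_k=u_{z_k,\lambda}$ solves (1) for $|t|<k^{1/\alpha}$, and
$$v_k(0)\ge2^{-\beta},\qquad v_k\le4^\beta\ \text{ for all }t<k^{1/\alpha}.$$
Set $v_k=0$ at later times; this does not affect the equation.

Take $\eta\in C_c^\infty(-1,1)$ with $0\le\eta\le1$ and $\eta=1$ near $0$, and put $\eta_k(t)=\eta(k^{-1/\alpha}t)$. The commutator $[\partial_t^\alpha,\eta]$ is bounded on $L^\infty$, so by scaling $[\partial_t^\alpha,\eta_k]$ has norm $O(1/k)$. Thus
$$\mathcal L(\eta_kv_k)=\eta_kv_k^p+O(1/k)\quad\text{on }\mathbb R^{n+1}.$$
By (6), $\eta_kv_k=K_\mu*(\eta_kv_k)+O(\mu)$ for every $\mu>0$, uniformly in $k$. So the functions $\eta_kv_k$ are equicontinuous. A subsequence converges locally uniformly to a nonzero entire solution, contradicting Theorem 1. ∎

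## 7. Proof of Theorem 3

In this section $\alpha=1$ and $0<s<1$. For $M\ge\kappa$, let $\mathcal A_M$ be the set of solutions in $\mathbb R^n\times(-\infty,0)$ with $u\le M(-t)^{-\beta}$.

These solutions satisfy Duhamel's formula, so each is zero or strictly positive. We use the following standard consequences of the Hölder and Schauder estimates of [FR], applied to difference quotients.

- On each half-space $\{t\le-t_0<0\}$, the set $\mathcal A_M$ is bounded in $C^{1,\varepsilon}$ for some $\varepsilon>0$. In particular, it is compact in $C^1_{\rm loc}$.
- The functions $u$ and $u_t$ are smooth in $x$, and $\mathcal Lu_t=pu^{p-1}u_t$ holds pointwise.

Let $w\not\equiv0$ be as in Theorem 3. Then
$$u(x,t)=(-t)^{-\beta}w\big((-t)^{-1/2s}x\big)$$
belongs to some $\mathcal A_M$. So $w$ is positive and smooth, and
$$H:=\beta w+\frac1{2s}\,y\cdot\nabla w=u_t(\cdot,-1)$$
is bounded.

**Proposition 11.** *If $p\le p_S$, then $u_t>0$.*

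*Proof.* Put $m=2s\beta$ and $\gamma=m-\frac{n-2s}2$. The hypothesis says exactly that $\gamma\ge0$. Define
$$V(\rho,y)=u(y,-e^{-2s\rho})=e^{m\rho}w(e^\rho y).$$
Then $V_\rho=2se^{m\rho}H(e^\rho y)$, and
$$\frac{e^{2s\rho}}{2s}V_\rho+(-\Delta)^s_yV=V^p,\qquad V(\rho,e^zy)=e^{-mz}V(\rho+z,y)\quad(z\in\mathbb R). \tag{14}$$
The following hold uniformly for unit vectors $\omega$:

- $V(\rho,\omega)\to0$ as $\rho\to-\infty$.
- $V_\rho(\rho,\omega)>0$ for $\rho\le\rho_0$, because $H(0)=\beta w(0)>0$.
- $V(\rho,\omega)\ge c_0>0$ for $\rho\ge\rho_0$, because $w>0$ and $u(\cdot,t)\ge G_{t+1}*w$ for $-1<t<0$.

For $a<b$ let
$$W(a,b,y)=\frac{V(b,y)-V(a,y)}{b-a},\qquad W(a,a,y)=V_\rho(a,y).$$
We show that $W(a,b,\omega)>0$ for all $a\le b$ and all unit vectors $\omega$. This gives $H>0$.

*Step 1: a first contact point.* Suppose the claim fails. By the three properties above, $W(a,b,\omega)>0$ for all $b\ge a$ once $a$ is sufficiently negative. So $a+b$ attains its minimum on the closed set $\{W\le0\}$, at some $(a,b,\theta)$ with $|\theta|=1$. By continuity, $W(a,b,\theta)=0$ and
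$$W(a',b',\omega)\ge0\quad\text{whenever }a'\le b',\ \ a'+b'\le a+b,\ \ |\omega|=1. \tag{15}$$
Let $f=W(a,b,\cdot)$. This function is smooth and bounded on $\mathbb R^n$, and $f(\theta)=0$. We claim that
$$(-\Delta)^sf(\theta)\ge0. \tag{16}$$

Suppose first that $a<b$. Then $V(a,\theta)=V(b,\theta)$, and (15) gives $V(\rho,\theta)\ge V(a,\theta)$ for $a\le\rho\le b$. Hence $V_\rho(a,\theta)\ge0\ge V_\rho(b,\theta)$. Subtracting the equation in (14) at $a$ from that at $b$ gives (16).

If $a=b$, then $V_\rho(a,\theta)=0$, and $V_\rho(\rho,\theta)\ge0$ for $\rho\le a$. Hence $V_{\rho\rho}(a,\theta)\le0$. Differentiating the equation in $\rho$ gives (16).

*Step 2: logarithmic coordinates.* We have
$$(-\Delta)^sf(\theta)=-c_{n,s}\lim_{\varepsilon\downarrow0}\int\frac{f(y)\,dy}{(|y-\theta|^2+2\varepsilon|y|)^{(n+2s)/2}}.$$
With $2\varepsilon$ in place of $2\varepsilon|y|$, this follows from symmetry and dominated convergence. On $|y-\theta|<\frac12$ the two kernels differ by
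$$O\big(\varepsilon|y-\theta|(|y-\theta|^2+\varepsilon)^{-(n+2s+2)/2}\big).$$
Since $|f(y)|\le C|y-\theta|$ there, the resulting error is $O(\varepsilon^{1-s})$. Outside that ball, dominated convergence applies.

Substitute $y=e^z\omega$ and use the scaling relation in (14). For some $c>0$,
$$(-\Delta)^sf(\theta)=-c\lim_{\varepsilon\downarrow0}\int_{S^{n-1}}\int_{\mathbb R}k(z)F(z)\,dz\,d\omega, \tag{17}$$
where
$$k(z)=\frac{e^{-\gamma z}}{(\cosh z-\theta\cdot\omega+\varepsilon)^{(n+2s)/2}},\qquad F(z)=W(a+z,b+z,\omega).$$
For $n=1$, $d\omega$ is counting measure. The integrals converge absolutely because $|F(z)|\le Ce^{mz}$.

*Step 3: decomposition into intervals.* Fix $\omega$, $0<\varepsilon\le1$ and a level $l>0$. Let $(A,B)$ be a component of $\{k>l\}$. Then $B<\infty$, and we claim that $A+B\le0$. This is clear if $A=-\infty$. Otherwise $k(A)=k(B)$. Since $\gamma\ge0$, this forces $\cosh A\ge\cosh B$, and hence $A+B\le0$.

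By the definition of $W$,
$$\int_A^BF\,dz=\operatorname{av}_{[a+B,\,b+B]}V(\cdot,\omega)-\operatorname{av}_{[a+A,\,b+A]}V(\cdot,\omega). \tag{18}$$
The averages are point values if $a=b$, and the second is $0$ if $A=-\infty$.

We show that (18) is nonnegative. This is clear if $A=-\infty$. Otherwise the two intervals are mirror images about $\rho_*=\frac12(a+b+A+B)$, and $2\rho_*\le a+b$. By (15),
$$V(2\rho_*-\rho,\omega)\ge V(\rho,\omega)\qquad\text{for }\rho\le\rho_*.$$
Cancelling the overlap of the two intervals and reflecting what remains proves the assertion.

There is also a strict gain. Choose $L$, independent of $\omega$, so that (18) is at least $c_0/2$ whenever $A\le-L$ and $B\ge L$. On $[-L,L]$ we have $k>l_0>0$, with $l_0$ independent of $\omega$ and $\varepsilon$. Therefore
$$\int kF\,dz=\int_0^\infty\!\!\int_{\{k>l\}}F\,dz\,dl\ge\frac{l_0c_0}2.$$
By (17), $(-\Delta)^sf(\theta)<0$. This contradicts (16). ∎

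The last step uses the auxiliary function of Friedman and McLeod [FM]. For related results when $s=1$, see Choi and Huang [CH].

**Proposition 12.** *Let $p>1$. If $v\in\mathcal A_M$ and $v_t\ge0$, then $v_t\ge v^p$. Consequently $v\le\kappa(-t)^{-\beta}$.*

*Proof.* The class $\mathcal F=\{v\in\mathcal A_M:v_t\ge0\}$ is compact in $C^1_{\rm loc}$. It is invariant under scaling and spatial translations, and it contains $\kappa(-t)^{-\beta}$. Let $z_0=(0,-1)$ and
$$c=\min\{v_t(z_0)/v(z_0)^p:\ v\in\mathcal F,\ v(z_0)\ge\kappa\}\ge0.$$
For $v\in\mathcal F$, the function $J=v_t-cv^p$ satisfies
$$\mathcal LJ=pv^{p-1}J+cE, \tag{19}$$
where, at each fixed time,
$$E(x)=c_{n,s}\int\frac{v(y)^p-v(x)^p-pv(x)^{p-1}(v(y)-v(x))}{|x-y|^{n+2s}}\,dy\ge0.$$
By strict convexity, $E(x)=0$ only if $v$ is constant in space at that time.

Let $j=\min_{v\in\mathcal F}J(z_0)$, and suppose $j<0$. By invariance, $J\ge j(-t)^{-\beta-1}$ everywhere. For a minimizer, equality holds at $z_0$, so $\mathcal LJ(z_0)\le(\beta+1)j$. The definition of $c$ forces $v(z_0)<\kappa$ for this minimizer. Hence (19) gives
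$$\mathcal LJ(z_0)\ge pv(z_0)^{p-1}j>p\beta j=(\beta+1)j,$$
a contradiction. So $J\ge0$ everywhere, for every $v\in\mathcal F$.

Now take $v$ attaining $c$. Suppose $c=0$. Duhamel's formula gives
$$0=v_t(z_0)\ge\big(G_h*v_t(\cdot,-1-h)\big)(0)\qquad\text{for all }h>0.$$
So $v_t=0$ for $t<-1$. This is impossible, because $v(z_0)\ge\kappa$ and $v\to0$ as $t\to-\infty$. Thus $c>0$.

For this $v$, the function $J$ attains its minimum $0$ at $z_0$. By (19), $cE(z_0)=\mathcal LJ(z_0)\le0$. So $v(\cdot,-1)$ is constant, and the equation gives $v_t(z_0)=v(z_0)^p$. Hence $c=1$.

Therefore $v_t\ge v^p$ for all $v\in\mathcal F$. For $v\ne0$, integrating $(v^{1-p})_t\le-(p-1)$ from $t$ towards $0$ gives the stated bound. ∎

*End of the proof of Theorem 3.* Propositions 11 and 12 give $0<w\le\kappa$. By Duhamel's formula,
$$\frac d{dt}\int G_{-t}\,u(\cdot,t)\,dx=\int G_{-t}\,u(\cdot,t)^p\,dx.$$
By self-similarity, this says that
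$$\int(\beta w-w^p)\,G_1\,dy=0.$$
The integrand is nonnegative because $w^{p-1}\le\beta$. Hence $w\equiv\kappa$. ∎
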